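# COHOMOLOGY OF COMPACT LINEAR GROUPS OVER LOCAL FUNCTION FIELDS

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $F$ be a non-archimedean local field of residue characteristic $p$, and $\Gamma$ a compact subgroup of $GL_n(F)$. One says that $\Gamma$ is *of type $FP_\infty$* if the continuous cohomology group $H^j(\Gamma,M)$ is finite for every $j$ and every finite $p$-primary module $M$. Equivalently, the trivial module over the Iwasawa algebra $\mathbb F_p[[\Gamma]]$ has a resolution by finitely generated projective modules. The property depends only on the commensurability class of $\Gamma$, and for a pro-$p$ group it can be tested on $M=\mathbb F_p$.

When $F$ has characteristic zero, the Iwasawa algebra is noetherian by Lazard [Laz], and every $\Gamma$ is of type $FP_\infty$. This argument is lost in characteristic $p$, where $SL_2(\mathbb F_p[[t]])$ already contains an infinite elementary abelian subgroup. What is known there concerns degrees one and two. Finite presentability was proved for various Chevalley groups by Lubotzky and Shalev [LS] and by Capdeboscq, Lubotzky and Rémy [CLR], and for norm one groups of division algebras, with small exceptions, by Ershov [Er]. As far as we know, finiteness in all degrees has been open even for $SL_2(\mathbb F_p[[t]])$. We prove the following.

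**Finiteness Theorem:** *Let $F$ be a local field of characteristic $p$, and $G$ a simply connected semisimple $F$-group. If $p=2$, assume that no factor of $G$ is the Weil restriction of a special unitary group in an odd number of variables attached to a ramified quadratic extension. Then every compact open subgroup of $G(F)$ is of type $FP_\infty$.*

The group $G$ may be anisotropic or wildly ramified, and there is no condition on the size of the residue field. This generality allows us to treat linear groups with no given algebraic structure.

**Corollary:** *Let $F$ be a local field of odd characteristic. A compact completely reducible subgroup of $GL_n(F)$ is of type $FP_\infty$ if and only if it is topologically finitely generated.*

We do not settle the excluded unitary groups in characteristic two.

In §1 we use the Lang map to pass to the cohomology of a pro-algebraic group with coefficients in its own coordinate ring, which we then filter by weights. For finite groups of Lie type this method is due to Bendel, Nakano and Pillen [BNP]. Here the graded pieces are infinite dimensional. In characteristic zero they are described by the global Weyl modules of Chari and Pressley [CP] (see [CI], [FKM]), and Kato [Ka] has shown how Demazure functors act on these modules. We need no such description. Instead, in §4, we define the pieces by Drinfeld's differential graded quotient [Dr] and prove only that they have suitable finiteness properties. The inputs are a Demazure functor, studied in §3, and a vanishing theorem proved in §2. Over $\mathbb C$ the latter goes back to Garland and Lepowsky [GL], and the idea of comparing two affine Grassmannians is found in Teleman's work [Te]. The theorem and the corollary are proved in §5 and §6.

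**Notation:** We write $k$ for an algebraic closure of the residue field. Apart from coordinate rings, vector spaces over $k$ are pseudocompact, that is, inverse limits of finite dimensional spaces. Tensor products are completed, so that $\otimes_k$ and inverse limits are exact [Bru]. Complexes are indexed homologically and bounded below, and derived tensor products are computed by bar constructions. A complex is *finite* if each of its homology groups is finite dimensional. We use Nakayama's lemma in the following form: if $A$ is a power series ring over $k$ in finitely many variables and $M$ is a complex of $A$-modules, then $M\otimes^L_Ak$ is finite if and only if every $H_j(M)$ is finitely generated.

For an affine group scheme $\mathbf H$ over $k$, let $S(\mathbf H)$ be the algebra dual to $\mathcal O(\mathbf H)$. Its modules are the inverse limits of finite dimensional representations. We put $C(\mathbf H,M)=k\otimes^L_{S(\mathbf H)}M$. Its homology is dual to the rational cohomology $H^*(\mathbf H,M^*)$.

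## 1. Parahoric groups

A simply connected group is a product of Weil restrictions of absolutely almost simple ones, and type $FP_\infty$ is preserved by finite products. We therefore assume until §6 that $G$ is absolutely almost simple. Write $F=\mathbb F_q((t))$ and $\breve F=k((t))$.

The group $G$ is quasi-split over $\breve F$. Thus
$$G(\breve F)=H(k((y)))^\Sigma ,$$
where $H$ is a pinned split simply connected group, and $k((y))$ is a Galois extension of $\breve F$ whose group $\Sigma$ acts faithfully on $H$ by pinned automorphisms. Our hypothesis excludes the case $p=2$, $H=SL_{2n+1}$, $\Sigma\neq1$. We recall the following from Bruhat–Tits theory ([BT, §4], [Ti]).

– The $k$-group $\bar G=H^\Sigma$ is connected and semisimple. The pinning gives a Borel subgroup $B$ and a maximal torus $T$. Let $X$ be the character group of $T$, and $W$ the Weyl group. We fix a $W$-invariant euclidean norm on $X\otimes\mathbb R$.

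– The special parahoric $H(k[[y]])^\Sigma$ is the group of $k$-points of a closed subgroup $\mathbf K$ of the arc group $H[[y]]$. It is an inverse limit of smooth connected groups. Reduction modulo $y$ is a split surjection $\mathbf K\to\bar G$ with pro-unipotent kernel. The big cell of $H$ gives a dense open subscheme $\mathbf U^-\mathbf T\mathbf U^+$ of $\mathbf K$.

– The preimage $\mathbf I$ of $B$ is an Iwahori subgroup. Among the minimal parahorics properly containing $\mathbf I$, exactly one, $\mathbf P$, is not contained in $\mathbf K$. It has a Levi subgroup generated by $T$ and a copy of $SL_2$ in $H(k((y)))$. The positive root of this Levi subgroup is $-\theta$, where $\theta$ is a positive multiple of a dominant root of $\bar G$. The corresponding root subgroup lies in the kernel of $\mathbf K\to\bar G$.

– Choose a simple root $\alpha_i$ of $H$ in each $\Sigma$-orbit, with stabilizer $\Sigma_i$, and put $\mathcal O_i=k[[y]]^{\Sigma_i}$. The maps
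$$h_i(u)=\prod_{\gamma\in\Sigma/\Sigma_i}\gamma(\alpha_i^\vee(u))$$
identify $\prod_i\mathcal O_i^\times$ with $\mathbf T$. The restrictions $\omega_i$ of the corresponding fundamental weights freely generate the monoid of dominant weights in $X$.

Since $G$ is residually quasi-split [Ti, 1.10], we may arrange that the Frobenius $\varphi$ of $G(\breve F)$ preserves $\mathbf I$ and $\mathbf T$. It is then the Frobenius endomorphism of an $\mathbb F_q$-structure on $\mathbf I$, and $I=\mathbf I^\varphi$ is compact and open in $G(F)$. It acts on $X$ as $q$ times an isometry. It need not preserve $\mathbf K$.

We shall need changes of variable. Let $\delta$ be the $y$-adic valuation of $dt/dy$, and fix a sufficiently large integer $n_0$. By Hensel's lemma, a polynomial substitution
$$\phi(t)=t+\sum_{n\ge n_0}c_nt^n \tag{1}$$
lifts uniquely to an automorphism $\tilde\phi$ of $k[[y]]$ with $\tilde\phi(y)\equiv y \bmod y^{\delta+2}$. By uniqueness, $\tilde\phi$ commutes with $\Sigma$. Newton's iteration shows that the coefficients of $\tilde\phi(y)$ are polynomials in the $c_n$. Write $\phi^{(q)}$ for the substitution with coefficients $c_n^q$.

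**Lemma 1.1.** *For $\phi$ as in (1), there are automorphisms $r,r'$ of $\mathbf K$ which preserve $\mathbf I$, act on $\mathbf T$ through the lifts of $\phi$ and $\phi^{(q)}$ respectively, and satisfy $\varphi r=r'\varphi$ on $\mathbf I$.*

*Proof.* Let $r$ and $r''$ be the automorphisms of $H(k((y)))$ given by the two lifts. Extend Frobenius to an automorphism $\varphi_0$ of $k((y))$. By uniqueness of lifts, $\varphi_0r=r''\varphi_0$. As $\varphi$ preserves $\mathbf T$, we can write $\varphi=\operatorname{Ad}(\tau)\beta\varphi_0$, where $\beta\in\operatorname{Aut}(H)(k)$ and $\tau$ is a $k((y))$-point of the maximal torus of $H_{\rm ad}$. Hence
$$r':=\varphi r\varphi^{-1}=\operatorname{Ad}(\tau\, r''(\tau)^{-1})\,r''.$$
The element $\tau r''(\tau)^{-1}$ is a $k[[y]]$-point of that torus. It is fixed by $\Sigma$, because it normalizes the Zariski dense subgroup $G(\breve F)$. So $r'$ has the required properties. □

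From now on $S=S(\mathbf K)$. For $\chi\in X$ and a complex $P$ of $S$-bimodules, we put
$$\operatorname{Tr}_\chi(P)=C(\mathbf I,k_\chi\otimes P),$$
where $g\in\mathbf I$ acts on $P$ by $m\mapsto gm\varphi(g)^{-1}$. The same definition applies to $S(\mathbf I)$-bimodules.

**Lemma 1.2.** *If $\operatorname{Tr}_\chi(S)$ is finite for every $\chi$, then the Finiteness Theorem holds for $G$.*

*Proof.* Resolve the $\mathcal O(\bar G)$-module $\mathcal O(B)$, equivariantly for $B\times B$, by modules $\mathcal O(\bar G)\otimes V_a$ with $V_a$ finite dimensional. Since $B$ and $\bar G$ are smooth, the $\mathcal O(\bar G)$-dual complex has only one cohomology group, a twist of $\mathcal O(B)$ by a character. Pull this complex back along the flat map $\mathbf K\to\bar G$ and take $k$-duals. We find that a shifted twist of $S(\mathbf I)$ is quasi-isomorphic to a complex
$$\cdots\to S\otimes V_1\to S\otimes V_0.$$
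Each $V_a$ is filtered by characters. Hence $\operatorname{Tr}_\chi(S(\mathbf I))$ is finite for every $\chi$.

By Lang's theorem, $g\mapsto g\varphi(g)^{-1}$ identifies $\mathbf I/I$ with $\mathbf I$. Apply Shapiro's lemma [Ja, I.4.6, I.5.13] to the finite dimensional quotients of $\mathbf I$ and pass to the limit. This identifies the homology of $\operatorname{Tr}_\chi(S(\mathbf I))$ with $H_*(I,k_\chi)$. Every simple $k$-representation of $I$ is some $k_\chi$, so $I$ is of type $FP_\infty$. □

## 2. The trivial module

**Proposition 2.1.** *We have $H^j(\mathbf K,k)=0$ for all $j>0$.*

*Proof.* We first reduce to a graded group. The rotations $y\mapsto sy$ grade $\mathcal O(H[[y]])$ by non-negative integers. Give its quotient $\mathcal O(\mathbf K)$ the induced increasing filtration, and define $\mathbf K_0\subset H[[y]]$ by $\mathcal O(\mathbf K_0)=\operatorname{gr}\mathcal O(\mathbf K)$. The cochain complex of $\mathbf K_0$ is the associated graded of that of $\mathbf K$. The filtration is exhaustive and bounded below, so it suffices to treat $\mathbf K_0$.

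If $p\nmid|\Sigma|$, we choose $y$ with $y^{|\Sigma|}=t$, and then $\mathbf K_0=\mathbf K$. In this case put $\varpi=y$ and $\mathcal G(\Lambda)=H(\Lambda)^\Sigma$. Here $\Lambda$ stands for any of
$$R[\varpi],\quad R[\varpi^{-1}],\quad R[\varpi^{\pm1}],\quad R[[\varpi]],\quad R((\varpi)),\quad R[[\varpi^{-1}]],\quad R((\varpi^{-1})),$$
with $R$ a variable $k$-algebra.

Otherwise either $|\Sigma|=p$, and we put $\varpi=y$, or $|\Sigma|=6$ and $p=3$, and we put $\varpi=y^2$. As $H$ is not of type $A_{2n}$, root subgroups in the same $\Sigma$-orbit commute, and their coordinates can be chosen so that $\Sigma$ permutes them. The orbits of size $p$ give the short roots of $\bar G$, and those of size one give the long roots.

The kernel of $\mathbf K\to\bar G$ lies in the big cell. In root and simple coroot coordinates it is defined by linear conditions: the coordinates belonging to an orbit are the Galois conjugates of a single series fixed by the stabilizer. Passing to $\mathbf K_0$ replaces these tuples by their lowest terms. These are the multiples of $(\varpi^n,\dots,\varpi^n)$ for an orbit of size $p$, and of $\varpi^{pn}$ for an orbit of size one. Let $\kappa$ be the very special isogeny of $\bar G$, which is Frobenius on short root subgroups and an isomorphism on long ones. We conclude that $\mathbf K_0=\mathcal G[[\varpi]]$, where now
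$$\mathcal G(\Lambda)=\{g\in\bar G(\Lambda):\kappa(g)\text{ involves only powers of }\varpi^p\}.$$
Thus $\mathbf K_0$ is a special parahoric of a basic exotic pseudo-reductive group [CGP, Chap. 7].

In both cases we use two properties of $\operatorname{Gr}=\mathcal G((\varpi))/\mathcal G[[\varpi]]$.

(a) *The ind-scheme $\operatorname{Gr}$ is the union of an increasing sequence of Schubert varieties $Z$, and $R\Gamma(Z,\mathcal O)=k$ for each of them.* This is a consequence of the reducedness of the affine flag variety of a simply connected group, and of the fact that its Schubert varieties are normal with rational Demazure resolutions. These results are proved in [Fa] for split groups, in [PR] for tamely twisted groups, and in [Lo] for the exotic ones.

(b) *Put $\mathcal L=\mathcal G[\varpi^{\pm1}]$, $\mathcal L^+=\mathcal G[\varpi]$ and $\mathcal L^-=\mathcal G[\varpi^{-1}]$. Then $\mathcal L\to\operatorname{Gr}$ is a Zariski locally trivial $\mathcal L^+$-torsor.* Indeed, for a split group the multiplication
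$$\ker(\mathcal L^-\to\bar G)\times\mathcal G[[\varpi]]\to\mathcal G((\varpi))$$
is an open immersion [Fa]. The resulting factorization is unique. It therefore respects $\Sigma$-invariance, and also invariance of $\kappa(g)$ under rotation by the group scheme $\mu_p$. So the same assertion holds for our $\mathcal G$. This gives a section over an open part of $\operatorname{Gr}$, whose $\mathcal L(k)$-translates cover $\operatorname{Gr}$ by the Bruhat decomposition.

Consider now the double complex
$$\mathcal O\big((\mathcal L^-)^a\times\mathcal L\times(\mathcal L^+)^b\big)$$
of cochains for the two translation actions on $\mathcal L$. Functions on an ind-scheme are defined as an inverse limit. For an affine ind-scheme the transition maps are surjective, so there is no higher cohomology. By (b), the complex with $a$ fixed computes $R\Gamma((\mathcal L^-)^a\times\operatorname{Gr},\mathcal O)$, which is $\mathcal O((\mathcal L^-)^a)$ by (a). The total complex is thus quasi-isomorphic to the cochain complex of $\mathcal L^-$. Replacing $\varpi$ by $\varpi^{-1}$, we see that it is also quasi-isomorphic to that of $\mathcal L^+$.

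These maps commute with projection onto rotation degree $n$. For $n>0$, the group $\mathcal L^-$ has no non-zero cochains of rotation degree $n$. Hence the degree $n$ part of the cochain complex of $\mathcal L^+$ is exact. This part coincides with the degree $n$ part for $\mathbf K_0$, since only the coefficients of $\varpi^m$ with $m\le n$ enter its generators and relations. The degree zero part for $\mathbf K_0$ computes $H^*(\bar G,k)$, which equals $k$ by [Ja, II.4.11]. □

## 3. A Demazure functor

For $\mu\in X$, let $\pi(\mu)$ be the set of points of $X$ in the convex hull of $W\mu$. We call a finite set $\pi\subset X$ *saturated* if it contains $\pi(\mu)$ for each $\mu\in\pi$. A dominant $\lambda\in\pi$ is *extreme* if $\pi\setminus W\lambda$ is again saturated.

The torus $T$ gives orthogonal idempotents $1_\mu\in S$. The weight spaces of a left module $M$ are $M_\mu=1_\mu M$, and those of a right module $N$ are $N1_\mu$. A complex *has weights in $\pi$* if its homology does. The simple $S$-modules are the simple $\bar G$-modules $L(\lambda)$.

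For $\mathbf Q=\mathbf K$ or $\mathbf P$, put
$$\operatorname{ind}_{\mathbf Q}=S(\mathbf Q)\otimes^L_{S(\mathbf I)}-.$$
This functor is dual to sheaf cohomology on the flag variety $\mathbf Q/\mathbf I$. Kempf's vanishing theorem and the strong linkage principle [Ja, II.4.5, II.6.13] give the following facts.

(D1) For a $\mathbf Q$-module $M$, the map $\operatorname{ind}_{\mathbf Q}M\to M$ is a quasi-isomorphism.

(D2) The complex $\operatorname{ind}_{\mathbf Q}k_\mu$ is finite, with weights in $\pi(\mu)$. If $\mu$ is dominant for $\mathbf Q$, it is the Weyl module of highest weight $\mu$, in degree zero. Otherwise it has no weight in $W\mu$.

Define a complex of $S$-bimodules and a map $u$ by
$$\mathbb D=S\otimes^L_{S(\mathbf I)}S(\mathbf P)\otimes^L_{S(\mathbf I)}S,\qquad u:S\simeq S\otimes^L_{S(\mathbf I)}S\to\mathbb D .$$
We abbreviate $\mathbb D\otimes^L_SM$ to $\mathbb DM$.

For dominant $\lambda$, put $d=\langle\lambda,\theta^\vee\rangle$ and
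$$z_\lambda=n_\theta\, e^{(d)}1_\lambda\in1_\lambda S1_\lambda.$$
Here $n_\theta\in\bar G(k)$ represents the reflection $s_\theta$, and $e^{(d)}$ is the $d$-th divided power for the positive root subgroup of the Levi subgroup of $\mathbf P$. If $\lambda\neq0$, then $d>0$, and so $z_\lambda$ annihilates $L(\lambda)$.

**Lemma 3.1.** *Let $M$ be a complex of $S$-modules with weights in a saturated set $\pi$. Then $\mathbb DM$ has weights in $\pi$, and it is finite if $M$ is. If $\lambda$ is extreme in $\pi$, there is an isomorphism $\psi:H_*(M)_\lambda\to H_*(\mathbb DM)_\lambda$ such that $u=\psi z_\lambda$ on $H_*(M)_\lambda$.*

*Proof.* The first assertions follow from (D2). Suppose that $\nu\in W\lambda$ is dominant for $\mathbf Q$. For any complex $M'$ of $\mathbf I$-modules with weights in $\pi$, the natural map
$$\iota_{\mathbf Q}:M'_\nu\to(\operatorname{ind}_{\mathbf Q}M')_\nu$$
is a quasi-isomorphism. For $M'=k_\mu$ this is immediate from (D2), and the general case follows by dévissage and passage to the limit.

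The weight $s_\theta\lambda$ is dominant for $\mathbf P$, and $\lambda$ is dominant for $\mathbf K$. If $n$ is the standard Weyl element of the copy of $SL_2$ in $\mathbf P$, then
$$\psi=\iota_{\mathbf K}\,n\,\iota_{\mathbf P}\,n_\theta^{-1}$$
is therefore an isomorphism. For $v\in H_*(M)_\lambda$, the vector $\iota_{\mathbf P}v$ is a lowest weight vector for this $SL_2$, of weight $-d$. Hence $\iota_{\mathbf P}v=\pm n\,\iota_{\mathbf P}e^{(d)}v$. Since $u=\iota_{\mathbf K}\iota_{\mathbf P}$ on homology, we obtain $u=\pm\psi z_\lambda$. □

The antipode gives the corresponding statement for right modules.

**Definition 3.2.** A complex $M$ of left $S$-modules is *small* if $N\otimes^L_SM$ is finite for every finite dimensional right module $N$.

The same then holds for every finite complex $N$. Smallness is preserved by cones, and by tensoring over $k$ with a finite dimensional representation. It is defined similarly for right modules.

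**Lemma 3.3.** *If $k\otimes^L_SM$ is finite and the cone of $u:M\to\mathbb DM$ is small, then $M$ is small.*

*Proof.* We show that $N\otimes^L_SM$ is finite for each simple $N$, by induction on the norm of its highest weight. The trivial module is covered by the hypothesis. For non-trivial $N$, consider
$$N\to N\otimes^L_S\mathbb D\to H_0(N\otimes^L_S\mathbb D).$$
By Lemma 3.1, the composite kills an extreme weight space of $N$, and so is zero. The same lemma shows that the higher homology groups of the middle term are finite dimensional, with weights of smaller norm.

Apply $-\otimes^L_SM$. The first map acquires a finite cone by hypothesis, and the second by induction. Thus a zero map with source $N\otimes^L_SM$ has finite cone, and its source is finite. □

**Corollary 3.4.** *Every finite complex is small.*

*Proof.* By Proposition 2.1 and (D1), the lemma applies to $M=k$. Now tensor with finite dimensional modules and use dévissage. □

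## 4. Truncation by weights

For a saturated set $\pi$, let $S_\pi$ be the differential graded algebra obtained from $S$ by freely adjoining, for each dominant $\mu\notin\pi$, an element $\xi_\mu=1_\mu\xi_\mu1_\mu$ of degree one with $d\xi_\mu=1_\mu$. Its term of degree $r>0$ is
$$\prod_{\mu_1,\dots,\mu_r}S1_{\mu_1}\otimes1_{\mu_1}S1_{\mu_2}\otimes\cdots\otimes1_{\mu_r}S .$$
These terms are projective on both sides. The elements $\xi_\mu$ provide homotopies, so $S_\pi$ has left and right weights in $\pi$. In particular, $S_\emptyset$ is acyclic. The formula also shows that $M\to S_\pi\otimes_SM$ is a quasi-isomorphism whenever $M$ has weights in $\pi$, and likewise for right modules.

Fix an extreme weight $\lambda\in\pi$, and put
$$\pi'=\pi\setminus W\lambda,\qquad\Delta=S_\pi1_\lambda,\qquad\Delta'=1_\lambda S_\pi,\qquad\mathcal A=1_\lambda S_\pi1_\lambda .$$
Decompose the words in $S_{\pi'}$ at the occurrences of $\xi_\lambda$. This identifies $S_{\pi'}/S_\pi$ with a shifted bar construction, and gives a triangle
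$$\Delta\otimes^L_{\mathcal A}\Delta'\to S_\pi\to S_{\pi'}. \tag{2}$$
If $M$ has weights in $\pi$, then $M_\lambda\simeq\Delta'\otimes_SM$ is a dg $\mathcal A$-module, and (2) gives a triangle
$$\Delta\otimes^L_{\mathcal A}M_\lambda\to M\to S_{\pi'}\otimes_SM. \tag{3}$$
If $N$ is a complex of right modules with weights in $\pi'$, then
$$N\otimes^L_S\Delta\simeq N1_\lambda\simeq0. \tag{4}$$
The Chevalley anti-automorphism of $H$ commutes with $\Sigma$ and fixes $\mathbf T$ pointwise. All statements of this section therefore have mirror images, with left and right exchanged.

Write $\lambda=\sum\lambda_i\omega_i$. We introduce variables $y_{ij}$ for $1\le j\le\lambda_i$, and the ring of symmetric tensors
$$A=A_\lambda=\bigotimes_i(\mathcal O_i^{\otimes\lambda_i})^{\mathfrak S_{\lambda_i}}\subset k[[y_{ij}]].$$
It is a power series ring, over which $k[[y_{ij}]]$ is finite.

**Lemma 4.1.** *(i) There is an isomorphism $H_0(\mathcal A)\cong A$ under which $h_i(u)$ corresponds to $\prod_ju(y_{ij})$.*

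*(ii) If all the $y_{ij}$ are specialized to non-zero elements $x_{ij}\in sk[[s]]$, then the image of $z_\lambda$ is non-zero.*

*Proof. (i):* Adding a non-zero sum of positive roots to $\lambda$ takes us outside $\pi$. The dual of $H_0(\mathcal A)$ therefore consists of functions $f$ on $\mathbf K$, of weight $\lambda$, which are left $\mathbf U^-$-invariant and right $\mathbf U^+$-invariant. Such a function is determined by its restriction to $\mathbf T$.

We claim that $f(h_i(u)\tau)$, for $\tau\in\mathbf T$, is polynomial in the coefficients of $u$. A priori it may have a pole along $u(0)=0$. The rank one subgroup attached to $i$ is $SL_2(\mathcal O_i)$ or, with $p$ odd, $SL_3(k[[y]])^\Sigma$. On its big cell we have $f(g\tau)=f(h_i(g_{11})\tau)$. Moreover, every $u\in\mathcal O_i$ occurs as a corner entry $g_{11}$. For $SL_2$ this is clear. In the unitary case, choose $v$ with $v\bar v=u+\bar u$, and multiply the unipotent element with first row $(1,v,u)$ by the antidiagonal Weyl element. Since $f$ is regular on the whole subgroup, there is no pole.

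Thus $f|_{\mathbf T}$ is a polynomial, homogeneous of degree $\lambda_i$ in the $i$-th argument. The dual of the space of these polynomials is $A$, so we obtain a surjection $A\to H_0(\mathcal A)$.

Let $V_i$ be the simple $H$-module whose highest weight is the fundamental weight attached to $\alpha_i$. Let $\mathbf K$ act on
$$V=k[[y_{ij}]]\otimes\bigotimes_{i,j}V_i$$
by evaluation at $y=y_{ij}$ in the factor $(i,j)$. Its weights lie in $\pi(\lambda)\subset\pi$. Its $\lambda$-weight space is $k[[y_{ij}]]$, on which $A$ acts faithfully. This proves (i).

*(ii):* Specialize $V$ and invert $s$. Laurent series in $y$ can now be evaluated at each $x_{ij}$, so the copy of $SL_2$ in $\mathbf P$ acts. A generator of $V_\lambda$ is a lowest weight vector of weight $-d$ for this group. It is therefore not killed by $e^{(d)}$. □

Using the map $\mathcal A\to H_0(\mathcal A)=A$, we define
$$Y=Y_{\pi,\lambda}=\Delta\otimes^L_{\mathcal A}A,\qquad Y'=A\otimes^L_{\mathcal A}\Delta'.$$
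The canonical truncations of $\mathcal A$ are dg sub-bimodules. They give a filtration of $\Delta\otimes^L_{\mathcal A}\Delta'$ with successive quotients
$$Y\otimes^L_AH_b(\mathcal A)\otimes^L_AY'\,[b],\qquad b\ge0. \tag{5}$$
Only finitely many of these contribute in each degree. The next result is the main step of the proof.

**Proposition 4.2.** *For every saturated $\pi$ and every extreme $\lambda\in\pi$, the following statements and their mirror images hold.*

*(i) $Y\otimes^L_Ak$ is finite.*

*(ii) $Y$ is small.*

*(iii) Each $H_b(\mathcal A)$ is a finitely generated left $A$-module.*

*(iv) $S_\pi$ is small as a left module.*

*Proof.* We use induction on the cardinality of $\pi$. In particular, $S_{\pi'}$ is small on both sides.

*(i):* By (3), the complex $Y\otimes^L_Ak=\Delta\otimes^L_{\mathcal A}k$ is the fibre of $L(\lambda)\to S_{\pi'}\otimes_SL(\lambda)$. Both terms are finite.

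*(ii):* Let $N$ be finite dimensional. By (i), Corollary 3.4 and Nakayama's lemma, the homology groups of $N\otimes^L_SY$ are finitely generated over $A$. Suppose that one of them is infinite dimensional, and take the first such. Then $\lambda\ne0$, and its support contains a formal curve. We parametrize this curve by
$$y_{ij}\mapsto x_{ij}\in sR,\qquad R=k[[s]],$$
with the $x_{ij}$ not all zero. Put $Y_R=Y\otimes^L_AR$. The corresponding homology group of $N\otimes^L_SY_R$ has positive $R$-rank. We obtain a contradiction by proving that $Y_R$ is small.

Suppose first that every $x_{ij}$ is non-zero. Let $C$ be the cone of $Y_R\to\mathbb DY_R$. Both $S_{\pi'}$ and $S_{\pi'}\otimes^L_S\mathbb D$ have right weights in $\pi'$. Hence (4) gives $S_{\pi'}\otimes_SC\simeq0$, and (3) gives
$$C\simeq\Delta\otimes^L_{\mathcal A}C_\lambda.$$
Now $(Y_R)_\lambda\simeq R$. By Lemmas 3.1 and 4.1(ii), the homology of $C_\lambda$ is concentrated in degree zero, where its dimension is $\dim_kR/z_\lambda R<\infty$. Thus $C$ is finite by (i), and small by Corollary 3.4. Also $k\otimes^L_SY_R\simeq0$ by (4). Lemma 3.3 shows that $Y_R$ is small.

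Suppose next that some $x_{ij}$ vanish. Write $\lambda=\mu+\nu$, where $\nu$ is the sum of the $\omega_i$ over the pairs $(i,j)$ with $x_{ij}\neq0$. Both $\mu$ and $\nu$ are non-zero. The set $\mu+\pi(\nu)$ lies in $\pi$ and is not $W$-stable, so $|\pi(\nu)|<|\pi|$. The non-zero $x_{ij}$ make $R$ a finite $A_\nu$-algebra. By induction, the complex
$$Z=L(\mu)\otimes\big(Y_{\pi(\nu),\nu}\otimes^L_{A_\nu}R\big)$$
is small. It has weights in $\pi$. Moreover $Z_\lambda\simeq R$, with $h_i(u)$ acting by $\prod_ju(x_{ij})$. So (3) gives a triangle
$$Y_R\to Z\to S_{\pi'}\otimes_SZ.$$
For each finite dimensional $N'$, the complex $N'\otimes^L_SS_{\pi'}$ is finite. Hence the last term of the triangle is small, and so is $Y_R$.

*(iii):* We have
$$k\otimes^L_{\mathcal A}A\simeq(k\otimes^L_{\mathcal A}\Delta')\otimes^L_SY.$$
This is finite, by (ii) and the mirror image of (i). Hence $k\otimes^L_{\mathcal A}E$ is finite for every finitely generated $A$-module $E$.

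Assume that $H_a(\mathcal A)$ is finitely generated for $a<b$. Then $k\otimes^L_{\mathcal A}\tau_{<b}\mathcal A$ is finite. As $k\otimes^L_{\mathcal A}\mathcal A\simeq k$, so is $k\otimes^L_{\mathcal A}\tau_{\ge b}\mathcal A$. Its homology in degree $b$ is $k\otimes_AH_b(\mathcal A)$, and Nakayama's lemma applies.

*(iv):* By (2), it suffices to show that the complexes (5) are small. For finite dimensional $N$, the complex $N\otimes^L_SY$ is finite by (ii). It stays finite after applying $-\otimes^L_AH_b(\mathcal A)$, by (iii). It stays finite after applying $-\otimes^L_AY'$, by the mirror image of (i). □

## 5. Proof of the Finiteness Theorem

We fix $\chi\in X$ and keep the notation of §4. Put
$$\mathcal B=\operatorname{Tr}_\chi(Y\otimes_kY').$$
This is a complex of $A\otimes A$-modules, the first factor acting on $Y$ and the second on $Y'$. By (5), the complex $\operatorname{Tr}_\chi(\Delta\otimes^L_{\mathcal A}\Delta')$ has a filtration with quotients
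$$H_b(\mathcal A)\otimes^L_{A\otimes A}\mathcal B\,[b],\qquad b\ge0. \tag{6}$$

**Proposition 5.1.** *The complex $\operatorname{Tr}_\chi(\Delta\otimes^L_{\mathcal A}\Delta')$ is finite.*

*Proof.* For a finite dimensional $\mathbf I$-module $V$, the complex
$$C(\mathbf I,V\otimes Y)\simeq C(\mathbf K,\operatorname{ind}_{\mathbf K}V\otimes Y)$$
is finite, since $Y$ is small. The complex $k\otimes^L_AY'$ is also finite. By Nakayama's lemma, each $H_a(\mathcal B)$ is therefore finitely generated over the second factor of $A\otimes A$. By Proposition 4.2(iii), each $H_b(\mathcal A)$ is finitely generated over the first factor. In view of (6), it is enough to show that the supports of these two modules meet at most in the closed point.

Let $\mathfrak o$ be the valuation ring of the completed algebraic closure of $k((s))$. We represent points of the supports by pairs $(x,x')$ of tuples in the maximal ideal of $\mathfrak o$, giving the values of the two sets of variables $y_{ij}$. Regard $t$ as a power series in $y$. Let $D(x)$ be the set of non-zero values among the $t(x_{ij})$. Each value of $t$ has finitely many preimages, and $D(x)$ is empty only when $x=0$.

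The automorphisms in Lemma 1.1 fix every $1_\mu$, so they act on all the constructions of §4. Hence the annihilator of $H_b(\mathcal A)$ is stable under the lift of $(\phi,\phi)$. Since $\varphi r=r'\varphi$, the annihilator of $H_a(\mathcal B)$ is stable under the lift of $(\phi,\phi^{(q)})$. Modulo any power of the maximal ideal, these assertions are polynomial identities in the coefficients $c_n$ of (1). As $k$ is infinite, the supports remain stable when the $c_n$ are taken in $\mathfrak o$.

Let $(x,x')$ lie in the support of $H_a(\mathcal B)$. For $c\in k$, take
$$\phi(t)=t+c\,t^{n_0}\prod_{v\in D(x')}(t-v^{1/q}).$$
Then $\phi^{(q)}$ fixes every $t(x'_{ij})$. The support is finite over the second factor, so each $\phi(t(x_{ij}))$ takes only finitely many values as $c$ varies. This forces
$$\{v^q:v\in D(x)\}\subset D(x').$$
If instead $(x,x')$ lies in the support of $H_b(\mathcal A)$, we use $\phi(t)=t+c\,t^{n_0}\prod_{v\in D(x)}(t-v)$. Finiteness over the first factor then gives $D(x')\subset D(x)$.

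At a common point, the finite set $D(x)$ is thus stable under $v\mapsto v^q$. Its elements satisfy $0<|v|<1$, so it is empty. Then $D(x')$ is empty too, and $x=x'=0$. □

List the dominant weights as $\lambda^0=0,\lambda^1,\lambda^2,\dots$ in order of non-decreasing norm. The set $\pi_m=W\lambda^0\cup\dots\cup W\lambda^m$ is saturated, and $\lambda^m$ is extreme in it. Let $P_m$ be the complex $\Delta\otimes^L_{\mathcal A}\Delta'$ attached to $(\pi_m,\lambda^m)$.

**Proposition 5.2.** *For fixed $j$, we have $H_j(\operatorname{Tr}_\chi(P_m))=0$ for all sufficiently large $m$.*

*Proof.* Let $\mathbf N$ be the scheme-theoretic kernel of $\varphi:\mathbf I\to\mathbf I$, and identify $\mathbf I/\mathbf N$ with $\mathbf I$ through $\varphi$. The group $\mathbf N$ acts trivially on the factor $Y'$. Hence
$$\mathcal B\simeq Y'\otimes^L_{S(\mathbf I)}M,\qquad M=C(\mathbf N,k_\chi\otimes Y).$$
Apply the standard spectral sequence for Frobenius kernels [Ja, I.9.13–14] to the finite dimensional quotients of $\mathbf I$, and pass to the limit. It shows that each $T$-weight of $H_a(M)$ is a weight of $k_\chi\otimes Y$ plus at most $a$ terms $p^l\beta$, where $p^l\le q$ and $\beta$ is a $T$-weight of $\operatorname{Lie}\mathbf I$.

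These $\beta$ are zero or restrictions of roots of $H$, so their norms are at most a constant $c$. The identification $\mathbf I/\mathbf N=\mathbf I$ divides norms by $q$. After this identification, the weights of $H_a(M)$ therefore have norm at most
$$\frac{|\lambda^m|+|\chi|}{q}+ac .$$
For $a\le j$ and $m$ large, this is less than $|\lambda^m|$. By (D2), the complex $\operatorname{ind}_{\mathbf K}H_a(M)$ then has weights in $\pi_{m-1}$. The mirror image of (4) gives
$$Y'\otimes^L_{S(\mathbf I)}H_a(M)\simeq Y'\otimes^L_S\operatorname{ind}_{\mathbf K}H_a(M)\simeq0 .$$
So $\mathcal B$ has no homology in degrees at most $j$, and we conclude by (6). □

*Proof of the Finiteness Theorem.* The complexes $S_{\pi_m}$ form a decreasing sequence with intersection $S$. Since inverse limits are exact,
$$H_j(\operatorname{Tr}_\chi(S))=\varprojlim_mH_j(\operatorname{Tr}_\chi(S_{\pi_m})).$$
By (2) and Proposition 5.1, each term on the right is finite dimensional. By Proposition 5.2, applied in degrees $j$ and $j-1$, the transition maps are eventually isomorphisms. Thus $\operatorname{Tr}_\chi(S)$ is finite, and Lemma 1.2 completes the proof. □

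## 6. Linear groups

We use the following consequence of Pink's theorem [Pi, Thm. 0.2]. Let $\bar\Gamma$ be a compact subgroup of a finite product of absolutely simple adjoint groups over $F$, with Zariski dense image in each factor. Then there are local fields $E_i$ of characteristic $p$ and simply connected absolutely almost simple $E_i$-groups $G_i$ with the following property: the closed commutator subgroup of $\bar\Gamma$ is the quotient of a compact open subgroup of $\prod_iG_i(E_i)$ by a finite normal subgroup.

*Proof of the Corollary.* Let $\Gamma\subset GL_n(F)$ be compact and completely reducible. It is virtually pro-$p$, so type $FP_\infty$ implies topological finite generation.

Conversely, suppose that $\Gamma$ is topologically finitely generated. By complete reducibility it has no non-trivial normal unipotent subgroup. It therefore acts faithfully on the semisimplification of its representation over an algebraic closure of $F$. After a finite extension of $F$ and passage to an open subgroup, we may assume that $\Gamma$ is pro-$p$ and Zariski dense in a split connected reductive group. Let $\bar\Gamma=\Gamma/Z$ be its image in the adjoint group.

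Since $p$ is odd, the Finiteness Theorem applies to each of the groups $G_i$ above. The closed commutator subgroup of $\bar\Gamma$ is thus of type $FP_\infty$. The quotient by this subgroup is a finitely generated abelian pro-$p$ group, which is also of type $FP_\infty$. By the Hochschild–Serre spectral sequence, so is $\bar\Gamma$.

Finally, $Z$ is central, and we have an exact sequence
$$H^1(\Gamma,\mathbb F_p)\to H^1(Z,\mathbb F_p)\to H^2(\bar\Gamma,\mathbb F_p).$$
Its outer terms are finite, so $Z$ is a finitely generated abelian pro-$p$ group. A second application of the spectral sequence shows that $\Gamma$ is of type $FP_\infty$. □
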